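\documentclass[a4paper]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newtheorem*{closed_orbits_theorem}{Closed Orbits Theorem}
\newtheorem*{periodic_points_theorem}{Periodic Points Theorem}
\newtheorem*{index_theorem}{Index Theorem}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}

\title{Quasigeodesic flows and closed orbits in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Frankel's closed orbit theorem for quasigeodesic flows beyond dimension three. On a closed aspherical manifold of dimension at most five with hyperbolic fundamental group, a quasigeodesic flow has exponentially many closed orbits, unless there is a Cantor set at infinity any two of whose points are joined by an orbit. The exception never occurs for suspensions, so a homeomorphism of a closed aspherical 4-manifold whose mapping torus has hyperbolic fundamental group has exponentially many periodic points. In place of planar topology we use a homological index attached to each point at infinity, and a closing lemma for this index that holds in every dimension.
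\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
The suspension flow of a fibered hyperbolic 3-manifold has two properties that were exploited by Cannon and Thurston \cite{CT}: it is pseudo-Anosov, and its orbits lift to quasigeodesics. Calegari \cite{Cal} proposed that the second property, which is coarse, should force the first. Frankel \cite{Fr15} showed that a quasigeodesic flow already determines an invariant sphere-filling curve, and deduced that it has a closed orbit unless its action on the universal circle is hyperbolic M\"obius-like. He later removed this alternative \cite{Fr18}, and Frankel and Landry \cite{FL} proved Calegari's conjecture.

These arguments rest on the fact that the orbit space is a plane. The stable and unstable sets have circularly ordered ends, and Brouwer's translation theorem turns bounded orbits into fixed points. Neither tool survives in higher dimensions, where nonsingular flows without closed orbits are plentiful \cite{Wil}. Quasigeodesic flows do occur there. Italiano, Martelli and Migliorini \cite{IMM} found cusped hyperbolic 5-manifolds that fiber over the circle, and filled the cusps to obtain compact fibered pseudomanifolds with hyperbolic fundamental group. Martelli \cite{Mar} exhibited a pseudo-Anosov monodromy in one cusped example; see Stover's survey \cite{Sto}. But there is no Nielsen--Thurston theory for 4-manifolds, and we know of no earlier result showing that hyperbolicity of the group forces such a monodromy to have a periodic point.

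The purpose of this paper is to produce closed orbits in dimension five from the quasigeodesic property. To a point $\xi$ at infinity we attach the homology of the complement of its stable set, which is the union of the orbits ending at $\xi$. At the fixed point of a group element this is a Conley index. We show that it cannot vanish everywhere, and that whatever value it takes at a nonperiodic point is also taken at exponentially many periodic points. The Lefschetz formula then gives closed orbits, provided that the even and odd degrees do not cancel. In dimension five, cancellation requires many stable or unstable sets that separate, and we show that a typical separating set has no other homology.

The strategy of closing up a recurrent ray to a group element, and then finding a fixed point for that element, comes from \cite{Fr18}. The Conley index theory is due to Robbin--Salamon \cite{RS} and Mrozek \cite{Mr}.

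\subsection{Statement of results}
Let $M$ be a closed aspherical $n$-manifold, $n\geq 3$, whose fundamental group $G$ is word hyperbolic, and let $X$ be its universal cover. We consider quasigeodesic flows on $M$ that are either $C^1$ or suspensions of homeomorphisms. We also allow $M$ to be singular along finitely many closed orbits, which takes in the filled examples of \cite{IMM}. See Section~\ref{sec:flows} for the precise setting.

Each lifted orbit has two distinct endpoints in $\partial X$. A \emph{clique} is a subset of $\partial X$ any two of whose points are joined by an orbit, in at least one direction. We say that there are \emph{exponentially many} closed orbits if, for some $c>0$ and all large $T$, at least $e^{cT}$ of them have period at most $T$.

\begin{closed_orbits_theorem}
A quasigeodesic flow of dimension $n \leq 5$ either has exponentially many closed orbits or has a clique that is a Cantor set. If $n=3$ then it has exponentially many closed orbits.
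\end{closed_orbits_theorem}

The case $n=3$ is a new proof of Frankel's theorem for $C^1$ flows. The second alternative is very restrictive. Even a clique with three points contains a point that is the forward endpoint of one orbit and the backward endpoint of another. This is impossible if some coarsely Lipschitz function on $X$ tends to $\pm\infty$ at the two ends of each orbit, because asymptotic rays stay a bounded distance apart. So the first alternative holds for flows with a cross-section, and more generally for flows along which a quasimorphism tends to infinity.

\begin{periodic_points_theorem}
Let $F$ be a closed aspherical 4-manifold and $\psi:F\to F$ a homeomorphism whose mapping torus has word hyperbolic fundamental group. Then every map homotopic to $\psi$ has exponentially many periodic orbits.
\end{periodic_points_theorem}

Most of the proof is independent of the dimension. For $\xi\in\partial X$ let $W^+(\xi)\subset X$ be the union of the orbits with forward endpoint $\xi$, and put
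\[ V^+_q(\xi) = H_q\big(X, X\setminus W^+(\xi);\bQ\big). \]
Call $\xi$ \emph{periodic} if it is fixed by a nontrivial element of $G$.

\begin{index_theorem}
For a quasigeodesic flow of any dimension, $V^+_*(\xi)$ is finite dimensional for every $\xi$ and is nonzero for uncountably many $\xi$. If its Euler characteristic is nonzero at a single nonperiodic point, then the flow has exponentially many closed orbits.
\end{index_theorem}

\subsection{Future directions}
One would like to know that every quasigeodesic flow, in every dimension, has a closed orbit. Our results fall short of this in two ways. In dimensions four and five we cannot handle flows with a Cantor clique. In dimensions six and higher we cannot rule out cancellation between the degrees $2,\dots,n-3$. The Index Theorem reduces both problems to finding one nonperiodic point where the Euler characteristic is nonzero.

The five-dimensional examples we know of in print are the singular ones mentioned above. It would be interesting to know whether, for nonsingular examples, the closed orbits found here organize into a pseudo-Anosov structure and a sphere-filling map $S^3\to S^4$, as they do in dimension three.

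\section{Quasigeodesic flows and the homology of stable sets}
\subsection{Quasigeodesic flows}\label{sec:flows}
Let $M$ be a compact aspherical Euclidean neighborhood retract (ENR) whose fundamental group $G$ is nonelementary and word hyperbolic. Then $G$ is torsion-free. Lift a geodesic metric to the universal cover $X$, fix a base point $o$, and write $\oX=X\cup\partial X$. Let $\varphi$ be the lift of a flow on $M$. We call it \emph{quasigeodesic} if there are $k,\epsilon>0$ with
\[ |s-t|/k-\epsilon \leq d(\varphi_s x,\varphi_t x)\leq k|s-t|+\epsilon \]
for all $x\in X$ and $s,t\in\bR$. The action of $\bR$ is then proper, so the orbit space $P$ is Hausdorff and $X\cong P\times \bR$. In particular $P$ is an ENR.

We fix a finite, possibly empty, set of closed orbits in $M$ and call their lifts \emph{singular}. We assume that the nonsingular orbits form a dense, connected, orientable $(n-1)$-manifold in $P$, where $n\geq 3$ is the \emph{dimension} of the flow. This holds with no singular orbits for a $C^1$ flow on a closed $n$-manifold, and for the suspension of a homeomorphism of a closed $(n-1)$-manifold.

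The stability of quasigeodesics has two consequences (compare \cite{Cal}, \cite{Fr15}).
\begin{enumerate}
\item[(Q1)] The flow extends to a continuous map $X\times[-\infty,\infty]\to\oX$. Its values at $\pm\infty$ are the endpoint maps $e^\pm:X\to\partial X$, which are equivariant and satisfy $e^+(x)\neq e^-(x)$ for all $x$.
\item[(Q2)] If $A,O\subset\oX$ are disjoint closed sets, then some compact subset of $X$ meets every flow segment, finite or infinite, that has one end in $A$ and the other in $O$.
\end{enumerate}
We regard $e^\pm$ as maps on $P$ as well.

We will also use the following standard facts about hyperbolic groups \cite{Bow}. If $h_io\to\xi$ and $h_i^{-1}o\to\eta$, where $\xi,\eta\in\partial X$, then $h_i\to\xi$ uniformly on compact subsets of $\oX\setminus\{\eta\}$. Every $\xi\in\partial X$ is \emph{conical}, meaning that there are $h_i\in G$ with
\begin{equation}\label{eq:conical}
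h_io\to\xi,\qquad h_i^{-1}\xi\to\xi_0,\qquad h_i^{-1}o\to\eta_0,\qquad \xi_0\neq\eta_0 .
\end{equation}
Each $g\neq1$ has an attracting fixed point $g^+$ and a repelling fixed point $g^-$, and two elements that share one fixed point share both.

\begin{lemma}\label{lemma:Flowing}
Given disjoint closed sets $A,O\subset\oX$, there is a compact set $B\subset X$ with the following property. Every compact $Y\subset X\cap O$ with $e^+(Y)\subset A$, and every compact $Y\subset X\cap A$ with $e^-(Y)\subset O$, can be moved into $B$ by a homotopy along orbits.
\end{lemma}
\begin{proof}
Let $B_1$ be a compact neighborhood of the set given by (Q2). For each orbit, the set of times spent in $B_1$ has diameter at most some constant $D$. Each point of $Y$ has a neighborhood that is carried into $B_1$ by a single $\varphi_t$. Averaging these times with a partition of unity gives a continuous $\tau:Y\to\bR$ such that $\varphi_{\tau(y)}(y)$ lies in $B:=\varphi_{[-D,D]}(B_1)$.
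\end{proof}

All homology and cohomology has rational coefficients.

\begin{lemma}\label{lemma:FiniteRank}
In an ENR, the inclusion of a pair of compact sets in a pair of open sets induces a map of finite rank on total homology.
\end{lemma}
\begin{proof}
Write the space as a retract of an open subset of $\bR^N$. The inclusion then factors through a pair of finite cubical complexes.
\end{proof}

\subsection{The index at a point}
For $A\subset\oX$ set $W^\pm(A)=(e^\pm)^{-1}(A\cap\partial X)$. For closed $A$ define the graded vector space
\[ H^\pm(A)=H_*\big(X,X\setminus W^\pm(A)\big), \]
and write $V^\pm(\xi)=H^\pm(\{\xi\})$. We omit the sign $+$ when no confusion is possible. Everything we say has a counterpart for the reversed flow.

There are restriction maps $H(A)\to H(A')$ for $A'\subset A$, and we call the image of $s\in H(A)$ in $V(\xi)$ its \emph{germ} at $\xi$. Chains have compact support, so a chain that misses $W(\xi)$ also misses $W(A)$ for a neighborhood $A$ of $\xi$. It follows that $V(\xi)$ is the direct limit of the $H(A)$ over the closed neighborhoods of $\xi$, and that
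\begin{equation}\label{eq:closed}
\text{the set of points where $s\in H(A)$ has nonzero germ is closed.}
\end{equation}

Since $G$ has no fixed point in $\partial X$, we have $W(\xi)\neq X$. Since $X$ is contractible, this gives
\[ V_0(\xi)=0,\qquad V_q(\xi)=\widetilde H_{q-1}\big(X\setminus W(\xi)\big). \]
In particular $V_1(\xi)\neq0$ exactly when $W(\xi)$ separates $X$.

\begin{proposition}\label{prop:Nonvanishing}
There are uncountably many $\xi\in\partial X$ with $V(\xi)\neq0$.
\end{proposition}
\begin{proof}
Suppose not. Consider the sheaves $\mathcal H^k=R^ke^+_!\,\bQ$ on $\partial X$, whose stalks are the groups $H^k_c(W(\xi))$. If $\xi$ is not periodic then $W(\xi)$ contains no singular orbit, so Alexander duality identifies this stalk with $V_{n-k}(\xi)$. Hence the stalks vanish off a countable set $\Sigma$.

Such a sheaf is soft. Indeed, a section over a closed set $C$ extends to a closed $r$-neighborhood of $C$, where we may choose $r$ so that no point of $\Sigma$ lies at distance exactly $r$ from $C$, and it can then be extended by zero. The Leray spectral sequence therefore gives $H^n_c(X)=H^0(\partial X;\mathcal H^n)$.

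The singular orbits form a closed one-dimensional set whose complement is a connected orientable $n$-manifold. So $H^n_c(X)=\bQ$, and a generator can be supported in any nonempty open set. In particular $H^n_c(X\setminus W(\xi))\to H^n_c(X)$ is onto, which means that $H^n_c(W(\xi))=0$ for every $\xi$. Thus $\mathcal H^n=0$, a contradiction.
\end{proof}

\subsection{Charts}\label{sec:charts}
A \emph{chart} at a pair of distinct points $\xi_0,\eta_0\in\partial X$ consists of closed neighborhoods $A_0\subset A_1\subset A_2$ of $\xi_0$ and $O_0\subset O_1\subset O_2$ of $\eta_0$ in $\oX$, each contained in the interior of the next, with $A_2\cap O_2=\emptyset$. Apply Lemma~\ref{lemma:Flowing} to $A_2$ and $O_2$ to get a compact set $B$, which we may assume contains $o$. Define
\[ E=\text{the image of }\ H_*\big(B,B\setminus W(A_1)\big)\to H(A_0). \]
The set $B\setminus W(A_1)$ is contained in the compact set $B\setminus W(\Int A_1)$, which misses $W(A_0)$. So $E$ is finite dimensional by Lemma~\ref{lemma:FiniteRank}.

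If $gA_2\subset A_0$, let $T_g:H(A_0)\to H(A_0)$ be restriction to $gA_0$ followed by $g^{-1}$. Note that $T_{gg'}=T_{g'}T_g$. The next lemma says that zooming in brings every class into $E$.

\begin{lemma}\label{lemma:Zoom}
Suppose that $s\in H(A_0)$ is represented by a chain supported in a compact set $Y$. If $gA_2\subset A_0$ and $g^{-1}Y\subset O_2$, then $T_gs\in E$.
\end{lemma}
\begin{proof}
Translating by $g^{-1}$ gives a chain in $O_2$ that represents $T_gs$ and whose boundary misses $W(A_2)$. Subdivide it so that each simplex lies in $W(\Int A_2)$ or misses $W(A_1)$, and discard the simplices that miss $W(A_1)$. The boundary of what remains misses $W(A_1)$. By Lemma~\ref{lemma:Flowing} we can move this chain into $B$ along orbits, which does not change the value of $e^+$ at any of its points.
\end{proof}

Consider the semigroup
\[ \cS=\{g\in G : g(A_2\cup B)\subset\Int A_0 \text{ and } g^{-1}(O_2\cup B)\subset \Int O_0\}. \]
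Each $g\in\cS$ is nontrivial, with $g^+\in\Int A_0$ and $g^-\in\Int O_0$. By Lemma~\ref{lemma:Zoom}, $T_g$ preserves $E$.

\begin{lemma}\label{lemma:Periodic}
If $g\in\cS$ then $V(g^+)$ is isomorphic to the eventual image $\bigcap_kT_g^kE$, and each of its elements is the germ of an element of $E$.
\end{lemma}
\begin{proof}
The sets $g^kA_0$ form a neighborhood basis at $g^+$, so $V(g^+)$ is the direct limit of $H(A_0)$ under $T_g$. Every compact $Y\subset X$ has $g^{-k}Y\subset O_2$ for large $k$, so by Lemma~\ref{lemma:Zoom} we may replace $H(A_0)$ by $E$ in this limit. The claims follow because $E$ is finite dimensional.
\end{proof}

Reversing the flow exchanges the $A_i$ with the $O_i$ and $\cS$ with $\cS^{-1}$. So there is also a finite dimensional subspace $E^-\subset H^-(O_0)$ that maps onto $V^-(g^-)$ for every $g\in\cS$.

\subsection{Closing up rays}
The following piece of linear algebra is a version of the exterior algebra argument of Lov\'asz \cite{Lov}.

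\begin{lemma}\label{lemma:Transverse}
Let $E=I_j\oplus N_j$, $j=1,2,\dots$, be splittings of a finite dimensional vector space, with $\dim I_j$ constant. Then there is an infinite set $J$ such that $E=I_a\oplus N_b$ for all $a,b\in J$.
\end{lemma}
\begin{proof}
Let $\omega_j$ and $\nu_j$ generate the top exterior powers of $I_j$ and $N_j$. The matrix $(\omega_a\wedge\nu_b)$ has finite rank and nonzero diagonal entries. Color each pair $a<b$ according to which of $\omega_a\wedge\nu_b$ and $\omega_b\wedge\nu_a$ vanish, and use Ramsey's theorem to find an infinite monochromatic set $J$. If either product vanished on $J$ then the corresponding submatrix would be triangular, and would have infinite rank.
\end{proof}

\begin{proposition}[Closing lemma]\label{prop:Closing}
The space $V(\xi)$ is finite dimensional for every $\xi\in\partial X$. If $\xi$ is not periodic, then there are a chart and elements $g,h\in\cS$ with
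\[ gA_0\cap hA_0=\emptyset,\qquad g^{-1}O_0\cap h^{-1}O_0=\emptyset, \]
such that $V(w^+)\cong V(\xi)$, as graded vector spaces, for every nonempty positive word $w$ in $g$ and $h$.
\end{proposition}
\begin{proof}
Choose $h_i$ as in \eqref{eq:conical} and a chart at $\xi_0,\eta_0$. We may assume that $h_i^{-1}\xi\in\Int A_0$ for all $i$. Put $g_{ij}=h_i^{-1}h_j$. For fixed $i$ and $j\to\infty$, we have $g_{ij}\to h_i^{-1}\xi$ uniformly on $A_2\cup B$, and $g_{ij}^{-1}\to\eta_0$ uniformly on $O_2$ and on compact subsets of $X$. After passing to a subsequence, $g_{ij}\in\cS$ whenever $i<j$. Write $T_{ij}=T_{g_{ij}}$.

The sets $h_iA_0$ form a decreasing neighborhood basis at $\xi$, so $V(\xi)$ is the direct limit of copies of $H(A_0)$ under the maps $T_{ij}$. By Lemma~\ref{lemma:Zoom} it is also the direct limit of the copies of $E$. Hence $\dim V(\xi)\leq\dim E$.

Let $\pi_i:E\to V(\xi)$ be the map from the $i$th copy, so that $\pi_i=\pi_jT_{ij}$, and let $N_i$ be its kernel. After passing to a further subsequence, each $\pi_i$ is onto and $T_{i,i+1}$ kills $N_i$. Then $T_{ij}|_E$ has kernel $N_i$, and its image is a complement to $N_j$. This image is contained in that of $T_{j-1,j}|_E$ and has the same dimension, so it depends only on $j$; call it $I_j$. It is a graded subspace, and $\pi_j$ maps it isomorphically to $V(\xi)$.

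Let $J$ be given by Lemma~\ref{lemma:Transverse}. For $a,b,c\in J$ with $a<b$, the map $T_{ab}$ sends $E$ onto $I_b$ and restricts to an isomorphism $I_c\to I_b$. So if $w$ is any product of elements $g_{ab}$ with $a<b$ in $J$, then the eventual image of $T_w$ on $E$ is one of the $I_b$. By Lemma~\ref{lemma:Periodic}, $V(w^+)\cong V(\xi)$.

Now suppose that $\xi$ is not periodic. Choose $a,a'\in J$ with $h_a\neq h_{a'}$, so that $h_a^{-1}\xi\neq h_{a'}^{-1}\xi$. For large $b\in J$ the elements $g=g_{ab}$ and $h=g_{a'b}$ send $A_0$ into disjoint neighborhoods of these two points. Then $g^+\neq h^+$, hence $g^-\neq h^-$. Replacing $g$ and $h$ by large powers makes $g^{-1}O_0$ and $h^{-1}O_0$ disjoint as well.
\end{proof}

In the situation of the closing lemma, distinct words of the same length give disjoint sets $wA_0$ and disjoint sets $w^{-1}O_0$. So they have distinct attracting points. Moreover, each of the sets $\{w^+\}$ and $\{w^-\}$ has uncountable closure, since each infinite sequence of letters determines a nested sequence of these sets.

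\subsection{Stable sets that separate}
We now show that a typical separating stable set has no other homology. This is the only step in which cliques play a role.

\begin{lemma}\label{lemma:Contract}
Let $\xi\neq\xi'$, and suppose that no orbit runs from $\xi$ to $\xi'$. Then every compact $Y\subset W(\xi)$ has an open neighborhood $N\subset X\setminus W(\xi')$ whose inclusion in $X\setminus W(\xi')$ is null-homotopic.
\end{lemma}
\begin{proof}
First, $\xi$ is not in the closure of $W(\xi')$ in $\oX$. For suppose that $p_i\in W(\xi')$ converge to $\xi$. By (Q2) their forward orbits contain points $q_i$ that subconverge to some $q\in X$. By (Q1), $e^-(q)=\xi$ and $e^+(q)=\xi'$, contrary to assumption.

Choose $h_i$ as in \eqref{eq:conical} and a chart at $\xi_0,\eta_0$. Let $Y'$ be a compact neighborhood of $Y$, and let $B'\subset X$ be a compact set in which $B$ contracts. For large $i$ we have
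\[ Y'\subset h_iO_2,\qquad \xi\in h_i\Int A_2,\qquad \xi'\notin h_iA_2,\qquad h_iB'\cap W(\xi')=\emptyset, \]
where the last condition holds because $h_iB'$ converges to $\xi$. Put $N=\Int Y'\cap W(h_i\Int A_2)$. By Lemma~\ref{lemma:Flowing}, $N$ can be moved into $h_iB$ along orbits, none of which ends at $\xi'$. It then contracts in $h_iB'$.
\end{proof}

\begin{proposition}\label{prop:Walls}
Suppose that no clique is a Cantor set. Then there are only countably many $\xi$ such that $V_1(\xi)\neq0$ and $V_q(\xi)\neq0$ for some $q\geq2$.
\end{proposition}
\begin{proof}
For such a point $\xi$, some component of $X\setminus W(\xi)$ contains a cycle $z$ of positive dimension that does not bound in $X\setminus W(\xi)$, and some other component contains a point $a$. Since $X$ is an ENR, we can choose $z$ and $a$ from fixed countable families: use rational piecewise linear cycles and rational points in $\bR^N$, composed with the retraction. So if the proposition fails, then a single pair $(z,a)$ serves for all $\xi$ in an uncountable set $\Xi$.

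We claim that $\Xi$ is a clique. Suppose that distinct $\xi,\xi'\in\Xi$ are not joined by an orbit in either direction. Let $C$ be the component of $X\setminus W(\xi)$ that contains $z$, and let $C_1$ be the union of the others. Applying Lemma~\ref{lemma:Contract} to pairs of points of $W(\xi')$, with the roles of $\xi$ and $\xi'$ exchanged, shows that $W(\xi')$ lies in a single component of $X\setminus W(\xi)$.

This component must be $C$. Suppose otherwise, and write $z=\partial y$ in $X$. Let $N$ be the neighborhood that Lemma~\ref{lemma:Contract} provides for the intersection of $W(\xi)$ with the support of $y$. After subdividing, we can write $y=y_0+y_1$, where each simplex of $y_0$ lies in $C$ or in $N$, and each simplex of $y_1$ lies in $C_1$. The simplices of $\partial y_1=z-\partial y_0$ lie in $C_1$, so none of them lies in $C$, and therefore they all lie in $N$. Thus $\partial y_1$ is a cycle of positive dimension in $N$, and it bounds in $X\setminus W(\xi')$. The chain $y_0$ misses $W(\xi')$ too. Hence $z=\partial y_0+\partial y_1$ bounds in $X\setminus W(\xi')$, contradicting $\xi'\in\Xi$.

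It follows that the component $D$ of $X\setminus W(\xi)$ containing $a$ misses $W(\xi')$. So it is contained in the component $D'$ of $X\setminus W(\xi')$ containing $a$. By symmetry $D=D'$. The frontier of this set then lies in $W(\xi)\cap W(\xi')=\emptyset$, which is impossible since $X$ is connected. This proves the claim.

By (Q1) and (Q2), being joined by an orbit is a closed condition on pairs of distinct points. So the closure of $\Xi$ is a clique. It is an uncountable compact metric space, so it contains a Cantor set.
\end{proof}

\section{Closed orbits and the Conley index}
Fix a chart. Call $w\in\cS$ \emph{regular} if its fixed points are not the endpoints of a singular orbit. An orbit joining $w^+$ and $w^-$ meets $B$, and only finitely many singular orbits do so. Hence the elements of $\cS$ that are not regular have only finitely many fixed points between them.

For $w\in\cS$ consider the following subsets of the orbit space:
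\[ S=\{p\in P: e^+(p)=w^+\},\qquad U=\{p\in P: e^-(p)=w^-\},\qquad K=S\cap U. \]
We will use the Lefschetz formula for the Conley index \cite{Mr}. It says that for an isolated invariant set $K$ of a homeomorphism $f$ of an ENR, the cohomological Conley index is finite dimensional, and the fixed point index of $f$ near $K$ is the Lefschetz number of the induced automorphism. Part (2) below is an instance of time duality for the Conley index \cite{Sz}; we include a proof.

\begin{lemma}\label{lemma:Conley}
Let $w\in\cS$, and let $f$ be the homeomorphism $w^{-1}$ of $P$.
\begin{enumerate}
\item We have $\dim H^q_c(U)=\dim V_q^+(w^+)$ for all $q$. For $j\geq1$, the fixed point index of $f^j$ near $K$ is $\sum_q(-1)^q\tr\big((f^j)^*|H^q_c(U)\big)$.
\item If $w$ is regular then $\dim V^+_q(w^+)=\dim V^-_{n-1-q}(w^-)$ for all $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $N=\{p\in P: e^+(p)\in A_0,\ e^-(p)\in O_0\}$ is compact by (Q2). It is an isolating neighborhood for $f$ with maximal invariant set $K$, and together with $L=\{p\in N: e^+(p)\notin \Int wA_0\}$ it forms an index pair. The points whose backward $f$-orbit stays in $N$ are those of $U\cap N$. The sets $f^k(U\cap N)$ exhaust $U$, each lying in the relative interior of the next. So the inverse limit of $N/L$ under the index map is the one-point compactification of $U$, and the cohomological Conley index is $H^*_c(U)$ with the automorphism induced by $f$ (see \cite{RS}). The same applies to $f^j$, which gives the formula for the fixed point index.

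To compare with $V^+(w^+)$, put
\[ Y_k=\{p: e^-(p)\in w^{-k}\Int O_0\},\qquad Z_k=\{p: e^+(p)\in w^{-k}A_0\}, \]
and let $C_k=H_*(Y_k,Y_k\setminus Z_k)$ for $k\in\mathbb Z$. The $Y_k$ decrease and the $Z_k$ increase with $k$, so inclusion gives maps $C_{k+1}\to C_k$. Since $f$ identifies $C_k$ with $C_{k+1}$, these are all conjugate to a single endomorphism $\Theta$ of $C_0$.

By excision, as in Lemma~\ref{lemma:Zoom}, the map $C_{k+2}\to C_k$ factors through the homology of the compact pair $f^{k+1}(N,L)$, up to a bounded shift of indices. More precisely, the open pairs $(Y_k,Y_k\setminus Z_k)$ and the compact pairs $f^k(N,L)$ are interleaved by inclusions and excisions. Two things follow. A power of $\Theta$ has finite rank, by Lemma~\ref{lemma:FiniteRank}. And the direct limit of the duals $C_k^*$ as $k\to+\infty$ is the cohomological Conley index $H^*_c(U)$.

On the other hand, as $k\to-\infty$ the sets $Y_k$ exhaust the open set $\{e^-\neq w^+\}$, which contains $S$, while the sets $Z_k$ shrink to $S$. By excision, the direct limit of the $C_k$ in this direction is $H_*(P,P\setminus S)=V^+(w^+)$. In each degree, both limits have the dimension of the eventual image of $\Theta$. This proves (1).

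If $w$ is regular then $U$ is a closed subset of the orientable $(n-1)$-manifold of nonsingular orbits. Alexander duality gives $H^q_c(U)\cong H_{n-1-q}(P,P\setminus U)=V^-_{n-1-q}(w^-)$, which proves (2).
\end{proof}

Together with Propositions~\ref{prop:Nonvanishing} and~\ref{prop:Closing}, the next result completes the Index Theorem.

\begin{theorem}\label{thm:Euler}
If $\sum_q(-1)^q\dim V_q(\xi)\neq0$ for some nonperiodic $\xi$, then the flow has exponentially many closed orbits.
\end{theorem}
\begin{proof}
Take $g$ and $h$ from the closing lemma, put $d=\dim V(\xi)$, and let $w$ be a positive word of length $m$. The automorphism $f^*$ of $H_c^*(U)$ has at most $d$ distinct eigenvalues, none of them zero. Count each with the alternating sum of its multiplicities in the various degrees. These counts add up to the Euler characteristic of $V(\xi)$, so they are not all zero. By the Vandermonde determinant, the Lefschetz number of $(f^j)^*$ is nonzero for some $j$ with $1\leq j\leq d$.

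By Lemma~\ref{lemma:Conley}, $w^j$ fixes a point of $K$. That is, there is a $w^j$-invariant orbit from $w^-$ to $w^+$. It passes through a point $x\in B$, and $d(x,w^jx)$ is at most a constant times $m$. So it covers a closed orbit $\gamma_w$ of period at most $Cm$, where $C$ is independent of $w$.

A closed orbit of period at most $Cm$ has at most $C'm$ lifts that meet $B$, for another constant $C'$. The $2^m$ words of length $m$ have distinct attracting points. If $w'^{\pm}$ is a $G$-translate of the pair $w^\pm$, then it is the pair of endpoints of a lift of $\gamma_w$, and this lift meets $B$. So the pairs $w^\pm$ fall into at least $2^m/C'm$ distinct $G$-orbits, and the corresponding closed orbits are distinct.
\end{proof}

Separating stable sets give closed orbits in every dimension.

\begin{theorem}\label{thm:Separating}
Suppose that no clique is a Cantor set. If $W^+(\xi)$ separates $X$ for uncountably many $\xi$, or if $W^-(\xi)$ does, then the flow has exponentially many closed orbits.
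\end{theorem}
\begin{proof}
Reversing the flow if necessary, we can assume that $V^+_1(\xi)\neq0$ for uncountably many $\xi$. There are only countably many periodic points. So by Proposition~\ref{prop:Walls} there is a nonperiodic $\xi$ for which $V^+(\xi)$ is nonzero and concentrated in degree one. Apply Theorem~\ref{thm:Euler}.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of the Closed Orbits Theorem]
By Proposition~\ref{prop:Nonvanishing} there is a nonperiodic $\xi$ with $V^+(\xi)\neq0$. Take a chart and elements $g,h$ from the closing lemma, so that $V^+(w^+)\cong V^+(\xi)$ for every positive word $w$. The groups $V^\pm_q$ vanish for $q\leq0$. Applying Lemma~\ref{lemma:Conley}(2) to a regular word shows that $V^+_q(\xi)=0$ unless $1\leq q\leq n-2$.

If $V^+(\xi)$ is concentrated in a single degree then Theorem~\ref{thm:Euler} applies. This settles the case $n=3$. So suppose that it is nonzero in at least two degrees, and that no clique is a Cantor set. Since $n\leq5$, one of these degrees is $1$ or $n-2$.

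{\bf Case 1:} $V^+_1(\xi)\neq0$. Then $V^+_1(w^+)\neq0$ for every word $w$. By Lemma~\ref{lemma:Periodic}, each $w^+$ lies in the set of points at which some degree one element of $E$ has nonzero germ. This set is closed by \eqref{eq:closed}, because it suffices to consider a finite basis. So it contains the closure of $\{w^+\}$, which is uncountable, and Theorem~\ref{thm:Separating} applies.

{\bf Case 2:} $V^+_{n-2}(\xi)\neq0$. By Lemma~\ref{lemma:Conley}(2), $V^-_1(w^-)\neq0$ for every regular word $w$. This omits only finitely many of the points $w^-$, so the remaining ones still have uncountable closure. The argument of Case 1, with $E^-$ in place of $E$, shows that $W^-(\eta)$ separates $X$ for uncountably many $\eta$. Again Theorem~\ref{thm:Separating} applies.
\end{proof}

\begin{proof}[Proof of the Periodic Points Theorem]
Let $M$ be the mapping torus of $\psi$. The map $M\to S^1$ lifts to a coarsely Lipschitz function $X\to\bR$ that increases at unit speed along the suspension flow. So the flow is quasigeodesic, and no point of $\partial X$ is both a forward and a backward endpoint. In particular a clique has at most two points. The proof above therefore produces a nonperiodic point at which $V^+$ or $V^-$ has nonzero Euler characteristic.

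Follow the proof of Theorem~\ref{thm:Euler}, reversing the flow if necessary. The orbit space is the universal cover of $F$. For a word $w$ of length $m$, the element $w^{-j}$ acts on it as a lift of a nonzero power of $\psi$, whose exponent is at most a constant times $m$ in absolute value. No orbit runs from $w^+$ to $w^-$, so all fixed points of this lift lie in $K$, and their total index is nonzero. The centralizer of $w^j$ is cyclic and meets $\pi_1(F)$ trivially, so these points project injectively to a single fixed point class in $F$. This class is essential. The conjugacy class of $w^j$ or its inverse thus represents an essential fixed point class of a positive power of $\psi$.

Essential classes persist under homotopy \cite{Ji}. So for any map homotopic to $\psi$, this conjugacy class is represented by an iterate of a periodic orbit. The orbit determines the pair $w^\pm$ up to the action of $G$, and we saw that the words of length $m$ give at least $2^m/C'm$ inequivalent pairs.
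\end{proof}

\end{document}
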